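# Real extensions of typical surface flows are ergodic or reducible

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for almost every area-preserving surface flow, in any genus, every smooth observable of zero mean on a minimal component either is a coboundary or defines an ergodic $\mathbb R$-extension. Saddle loops and degenerate perfect saddles are allowed, and no invariant distribution is required to vanish. The same dichotomy holds over almost every interval exchange, for piecewise smooth cocycles with or without logarithmic and power singularities. Under a sign condition on the singularities, ergodicity holds over every ergodic interval exchange.

## 1. Introduction

Let $\Psi_t$ be a smooth area-preserving flow on a closed oriented surface $M$. We assume that each fixed point is a centre or a *perfect saddle*: in some chart its local Hamiltonian is $\operatorname{Im}z^m$, where $m\ge2$ is the multiplicity. This includes all non-degenerate saddles. For a minimal component $M'$ and a function $f$, consider the flow on $M'\times\mathbb R$
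$$\Psi^f_t(p,y)=\Big(\Psi_tp,\ y+\int_0^tf(\Psi_sp)\,ds\Big).$$
It preserves an infinite product measure, and the basic question is when it is ergodic. There are two evident obstructions. The mean of $f$ may be nonzero, or $\Psi^f$ may be *reducible*, meaning that $\int_0^tf\circ\Psi_s\,ds=U\circ\Psi_t-U$ for a measurable $U$. We show that typically there is no other obstruction.

A return map of $\Psi^f$ is a skew product $T_\varphi(x,t)=(Tx,t+\varphi(x))$ over an interval exchange transformation (IET) $T$. Saddles produce logarithmic or power singularities of $\varphi$.

### Previous results

* For rotations and one logarithmic singularity, ergodicity was proved for every irrational angle in the symmetric case [FrL], and for almost every angle in the asymmetric case by Fayad and Lemańczyk [FL]. The latter paper leaves three problems open: all irrational angles, power singularities, and IETs. See also the questions in [DF].
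* Frączek and Ulcigrai [FU2] proved the dichotomy "ergodic or reducible" for almost every minimal flow with non-degenerate saddles, for $f$ in the kernel of $g$ invariant distributions, where $g$ is the genus. This excludes all observables whose ergodic integrals grow like a power of time.
* Berk, Trujillo and Ulcigrai [BTU] and Berk, Frączek and Trujillo [BFT] treated odd or antisymmetric cocycles over symmetric IETs, with logarithmic or slowly varying singularities. In [BFT], ergodicity is conjectured for flows with saddle loops and perfect saddles when the distributions responsible for power growth vanish and a logarithmic term is present. Two special cases are proved there.
* For bounded cocycles there are results for IETs of periodic type [CF], for linear cocycles over symmetric IETs [BTW], and for step functions with additional, generically placed jumps [CR, ABT]. For cocycles constant on the exchanged intervals and with power growth, there are non-ergodic examples [FU1]. I know of no ergodicity result for such cocycles over a typical IET.

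### New results

"Almost every flow" refers to the Katok fundamental class, as in [FU2, BFT].

**Theorem A.** *For almost every flow the following holds. Let $M'$ be a minimal component, and let $f\in C^m(M)$ have zero mean on $M'$, where $m\ge2$ bounds the multiplicities of the saddles. Then $\Psi^f$ is ergodic or reducible. The reducible $f$ form a subspace of finite codimension, and they vanish at all saddles of $M'$.*

The proof also gives the conjecture of [BFT] for almost every flow (Section 7).

Let $T$ exchange the intervals $I_\alpha=[\beta_{\alpha-1},\beta_\alpha)$, where $0=\beta_0<\dots<\beta_d=1$, and let $\lambda$ be the vector of their lengths. "Almost every $T$" means every irreducible permutation and Lebesgue almost every $\lambda$. Let $\delta(x)=\min_i|x-\beta_i|$.

For $s>0$ put $\kappa_0(s)=-\log s$, and put $\kappa_\gamma(s)=s^{-\gamma}/(\gamma(\gamma+1))$ for $0<\gamma<1$. Thus $\kappa_\gamma''(s)=s^{-2-\gamma}$. Put $\kappa_\gamma(s)=0$ for $s\le0$. Consider finite sums
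$$P(x)=\sum_{i=1}^{d-1}\sum_{\gamma\in[0,1)}\big(a^+_{i\gamma}\kappa_\gamma(x-\beta_i)+a^-_{i\gamma}\kappa_\gamma(\beta_i-x)\big)$$
with arbitrary real coefficients. Call $\varphi=P+\psi$ *admissible* if $\psi$ is $C^2$ inside each $I_\alpha$ and one of the following holds:

* **(s)** $P\ne0$ and $\psi''=o(\delta^{-2})$ as $\delta\to0$;
* **(r)** $P=0$ and $\psi''=O(\delta^{-2+\varepsilon})$ for some $\varepsilon\in(0,1)$.

A singular term at $0$ or $1$ can be moved to an interior $\beta_i$ by adding a coboundary.

**Theorem B.** *For almost every $T$ and every admissible $\varphi$ of zero mean, either $T_\varphi$ is ergodic or $\varphi=u\circ T-u$ with $u$ bounded. In case* (s), *$T_\varphi$ is always ergodic.*

The next theorem needs no arithmetic hypothesis. Let $\varphi$ be $C^2$ inside each $I_\alpha$. An end of $I_\alpha$ is *regular* if $\varphi''$ is bounded near it. It is *singular of sign $\pm$* if $\pm\varphi''\asymp w(s)$ as the distance $s$ to that end tends to $0$. Here $w$ may depend on the end, is non-increasing on $(0,2]$, and satisfies $w(s)\ge cs^{-2}$ and $w(s/2)\le Cw(s)$.

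**Theorem C.** *Let $T$ be any ergodic IET and let $\varphi\in L^1$ have zero mean. Suppose that every end is regular or singular, and that the left ends $\beta_1,\dots,\beta_{d-1}$ are singular. Suppose that the singular left ends have a common sign, and that the singular right ends have a common sign. Then $T_\varphi$ is ergodic. The same holds with left and right exchanged.*

**Corollary D.** (a) *Over every irrational rotation, a zero-mean function with one logarithmic or integrable power singularity defines an ergodic skew product.*

(b) *Let $\Psi_t$ be ergodic on a minimal component $M'$ containing a saddle. If $f\in C^m$ has zero mean on $M'$ and is positive at all saddles of $M'$, then $\Psi^f$ is ergodic.*

For (a), cut the circle at the image of the singular point and apply Theorem C. This settles the first two problems of [FL]. The third asks about logarithmic singularities over an ergodic IET. The answer is yes for almost every IET, and yes for all ergodic IETs under the sign condition. Section 8 shows that it is no without any hypothesis.

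### Methods

For singular cocycles we use recurrence in place of tightness of Birkhoff sums. We first choose a return time, and then apply Lebesgue's density theorem at the scale where the corresponding sum varies by a bounded amount. Density points are also used in [FL], and recurrence along selected scales in [CR].

For piecewise constant cocycles we use ideas from the theory of Bernoulli convolutions. Following Shmerkin [Sh], we split a sum of independent variables into a part with Fourier decay and a part of full dimension. The decay comes from an Erdős–Kahane argument, as in [BS]. Full dimension is an analogue of Hochman's theorem [H], which we prove by variance summation [Va, KK]. The zero-mean condition and the positivity of visit vectors make these arguments work for *every* cocycle over a typical IET.

We write $S_n\varphi=\sum_{0\le k<n}\varphi\circ T^k$. Constants $c,C>0$ may change from line to line.

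## 2. Returns to density points

Let $T$ be ergodic and let $\varphi\in L^1$ have zero mean. Given a set $G$ of positive measure, a *return* is a pair $(x,n)$ with
$$n\ge1,\qquad x\in G,\qquad T^nx\in G,\qquad |S_n\varphi(x)|\le1 .$$
By Atkinson's theorem [At], almost every $x\in G$ has infinitely many returns.

Let $\mathcal L$ be the compact space of 1-Lipschitz functions $\mathbb R\to[0,1]$, with a metric $\varrho$ for locally uniform convergence. Put $\tau_aF(t)=F(t-a)$.

Suppose that $T_\varphi$ is not ergodic. Convolve the indicator of a nontrivial invariant set, in the variable $t$, with the standard Gaussian. This gives a measurable map $x\mapsto F_x\in\mathcal L$ such that, on an invariant conull set,
$$F_{T^nx}=\tau_{S_n\varphi(x)}F_x. \tag{1}$$
The set where $F_x$ is constant is $T$-invariant. It is null: otherwise, as Gaussian convolution is injective, our invariant set would be a union of fibres and hence trivial.

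By the theorems of Lebesgue and Egorov, every set of positive measure contains a set $G$ of positive measure on which (1) holds, on which $F_x$ stays in a compact set of nonconstant functions, and for which
$$\lim_{r\to0}\ \sup_{x\in G}\ \frac1r\int_{|y-x|<r}\varrho(F_y,F_x)\,dy=0 .$$
We call such a set $G$ *uniform*.

**Lemma 1.** *Let $(x_j,n_j)$ be returns to a uniform set, with $F_{x_j}\to F$. Let $r_j\to0$ be nonzero reals such that $T^{n_j}$ is a translation between $x_j$ and $x_j+r_j$. Suppose that*
$$S_{n_j}\varphi(x_j+r_ju)-S_{n_j}\varphi(x_j)\to g(u)\qquad(0<u\le1),$$
*with $g$ continuous. Then $\tau_{g(u)}F=F$ for all $u\in(0,1]$. In particular, $g$ is constant.*

*Proof.* We may assume $S_{n_j}\varphi(x_j)\to b$, so that $F_{T^{n_j}x_j}\to\tau_bF$. By uniformity,
$$F_{x_j+r_ju}\to F,\qquad F_{T^{n_j}x_j+r_ju}\to\tau_bF$$
in measure as functions of $u$, hence almost everywhere along a subsequence. Now (1) gives $\tau_{b+g(u)}F=\tau_bF$ for almost every $u$, and by continuity for all $u$. Since $F$ is nonconstant, its group of periods is discrete, so $g$ is constant. ∎

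## 3. Proof of Theorem C

We may assume that the left sign is $+$. Put $p=1$ if there are singular right ends of sign $-$, and $p=2$ otherwise. Let $\chi=(-1)^p\varphi^{(p)}$.

Near each singular end we have $\chi\asymp W(s)$, where $W=w$ if $p=2$ and $W(s)=\int_s^2w$ if $p=1$. On $(0,1]$ the function $W$ is non-increasing, $W(s/2)\le CW(s)$, and $W(s)\ge cs^{-p}$. For $y\in I_\alpha$, let $W_L(y)-1$ and $W_R(y)$ be these weights evaluated at the distances from $y$ to the left and right ends of $I_\alpha$. A regular end has weight $0$. Then
$$c(W_L+W_R)-C\le\chi\le C(W_L+W_R),\qquad \int W_L=\infty .$$

Suppose that $T_\varphi$ is not ergodic. Fix a typical point $x$ of a uniform set. It has infinitely many returns, and $S_nW_L(x)/n\to\infty$.

Let $\ell_n$ be the least distance from $T^kx$, $0\le k<n$, to the left end of its interval. Then $0<\ell_n\to0$. If the minimum is attained at the end $0$ at a time $k\ge1$, it is also attained at the end $T^{-1}0\ne0$ at time $k-1$. So for large $n$ it is attained at a singular end, and $S_nW_L(x)\ge c\ell_n^{-p}$.

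The map $T^n$ is a translation on $[x-\ell_n/2,x]$. For $0\le s\le\ell_n/2$ put $h_n(s)=S_n\varphi(x-s)-S_n\varphi(x)$. For large $n$,
$$h_n^{(p)}(s)=S_n\chi(x-s)\asymp S_nW_L(x)+S_nW_R(x-s).$$
The last term is non-increasing in $s$. Hence
$$h_n^{(p)}\ge c\ell_n^{-p},\qquad h_n^{(p)}(s)\le C\min_{[0,s]}h_n^{(p)} . \tag{2}$$

If $|h|\le\eta$ on an interval of length $l$, then $\min h^{(p)}\le16\eta l^{-p}$ there, as one sees by taking a $p$-th difference. So (2) gives $\max|h_n|\ge\eta_0>0$ for all large $n$.

Fix $\eta\in(0,\eta_0)$. Let $r_n$ be the first $s$ with $|h_n(s)|=\eta$, and put $g_n(u)=h_n(r_nu)$. The same observation and (2) give, on $(0,1]$,
$$|g_n|\le\eta,\qquad|g_n(1)|=\eta,\qquad0<g_n^{(p)}(u)\le Cu^{-p}.$$
Thus the $g_n$ are equicontinuous on compact subsets of $(0,1]$. Along a subsequence of the return times of $x$ they converge to a continuous $g$ with $|g(1)|=\eta$. By Lemma 1, $F_x$ has period $\eta$. This holds for every $\eta<\eta_0$, so $F_x$ is constant, a contradiction. ∎

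## 4. Singularities of arbitrary signs

We use the following known discrepancy bound [Z, MMY]. For almost every $T$ there are $C$ and $\vartheta<1$ such that, for all $h$ of bounded variation,
$$\Big\|S_nh-n\int h\Big\|_\infty\le Cn^{\vartheta}\operatorname{Var}h. \tag{3}$$

An admissible $\varphi$ satisfies $|\varphi|+\delta|\varphi'|\le C\delta^{-\gamma}$ for some $\gamma\in(0,1)$. If its mean is zero, truncating at $\delta=r$ gives $\|S_n\varphi\|_1\le C(n^\vartheta/r+nr^{1-\gamma})$. Taking $r=n^{(\vartheta-1)/2}$, we obtain $b\in(0,1)$ with
$$\|S_n\varphi\|_1\le Cn^{1-b}. \tag{4}$$

Singularities of opposite signs may nearly cancel at some scales. The next two lemmas produce returns at scales where they do not.

**Lemma 2.** *Assume (4), and let $|G|>0$. There is $\eta>0$ with the following property. If measurable sets $B_j\subset[0,1)$ satisfy $\limsup_JJ^{-1}\sum_{j<J}|B_j|<\eta$, then for infinitely many $j$ there is a return $(x,n)$ with $2^j<n\le2^{j+1}$ and with $x$ or $T^nx$ outside $B_j$.*

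*Proof.* Let $A=G\times[0,1]$, let $\mathbb E$ be the average over $A$, and put $R_N(z)=\#\{|k|\le N:T_\varphi^kz\in A\}$. The sum of $1_A/R_N$ over any $N+1$ consecutive points of an orbit is at most $1$. We use this twice.

First, by invariance of the measure,
$$\int_A\frac{R_{2N}}{R_N}=\int_A\sum_{|k|\le2N}\frac{1_A}{R_N}\circ T_\varphi^{k}\le4|G|. \tag{5}$$
Second, integrate $\sum_{0\le k<N}(1_A/R_N)\circ T_\varphi^k$ separately over $|t|\le L+1$ and $|t|>L+1$. This gives
$$N\int_A\frac1{R_N}\le2L+2+\sum_{k<N}|\{|S_k\varphi|>L\}|\le2L+2+\frac{CN^{2-b}}L .$$
Take $L=N^{1-b/2}$. Jensen's inequality gives $\mathbb E\log R_N\ge\frac b2\log N-C$.

If the conclusion fails, then for large $j$ we have $R_{2^{j+1}}=R_{2^j}$ at all $(x,t)\in A$ with $x\notin B_j$. Using $\log u\le\sqrt u$, Cauchy–Schwarz and (5), we get
$$\mathbb E\log(R_{2^{j+1}}/R_{2^j})\le2\sqrt{|B_j|/|G|}.$$
Averaging over $j$ yields $\frac b2\log2\le2\sqrt{\eta/|G|}$, which is false for small $\eta$. ∎

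**Lemma 3.** *For almost every $T$ and every $\eta>0$ there are $c,R>0$ and a set of "good" integers $j$, of lower density greater than $1-\eta$, with the following property. Let $j$ be good, $N=2^j$ and $N<n\le2N$. Suppose that the points $x_k=T^kx$, $0\le k<n$, avoid the $\beta_i$. Then the numbers $p_{ik}=N(\beta_i-x_k)$, $1\le i<d$, satisfy:*

1. *for each $i$, both $[-R,0]$ and $[0,R]$ contain some $p_{ik}$;*
2. *$|p_{ik}-p_{il}|\ge c$ if $k\ne l$;*
3. *$|p_{ik}-p_{i'l}|\ge c$ if $i\ne i'$ and $|p_{ik}|\le R$.*

*Proof.* The statement is unaffected by rescaling, so we do not normalize $\lambda$. Veech's construction [Y] realizes $T$ as the return map of the vertical flow to a horizontal segment $I$ in a translation surface $\omega$ with singular set $\Sigma$. The vertical ray from each interior $\beta_i$ hits $\Sigma$. The lengths and suspension data are period coordinates.

Let $a(\omega)$ be the infimum of those $R$ for which every horizontal segment of length $R$ meets every vertical segment of length $1$. Let $b_L(\omega)$ be the minimum of $|\operatorname{Re}\int_\zeta\omega|$ over paths $\zeta$ of length at most $L$, closed or with ends in $\Sigma$, such that $\int_\zeta\omega\ne0$. Almost everywhere $a<\infty$, because the horizontal flow is minimal. Almost everywhere $b_L>0$, because only finitely many relative homology classes are involved.

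Let $\omega_j=\operatorname{diag}(2^j,2^{-j})\omega$. The Masur–Veech measure on surfaces of a given area is finite and invariant. So, by Birkhoff's theorem, for almost every $\omega$ each sequence $a(\omega_j)$ and $1/b_L(\omega_j)$, $L\in\mathbb N$, is bounded outside a set of $j$ of arbitrarily small density. By Fubini, almost every $T$ has such a suspension with all return times at least $1$.

Choose $R$, then a large $L$, then $c<1$. Call $j$ good if it is large, $a(\omega_j)<R$ and $b_L(\omega_j)\ge c$. In $\omega_j$ the vertical segment from $x_0$ to $x_{n-1}$ has length between $1$ and a constant. This gives 1.

For 2 and 3 we may assume that the difference in question is at most $1$. For 2, go vertically from $x_k$ to $x_l$ and return along $I$. For 3, go from $\Sigma$ down to $\beta_i$, along $I$ to $x_k$, vertically to $x_l$, along $I$ to $\beta_{i'}$, and up to $\Sigma$. In $\omega_j$ each path has length at most $L$, and its real period is the difference in question, up to sign.

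It remains to see that the periods are nonzero. This is clear for 2. In 3, a zero imaginary period forces $|k-l|$ to be bounded independently of $j$. But $x_k$ and $x_l$ lie within $(R+1)/N$ of $\beta_i$ and $\beta_{i'}$. For large $j$, a one-sided orbit of one of these partition points would then hit the other. This does not happen for almost every $\lambda$. ∎

**Proposition 4.** *For almost every $T$, let $\varphi$ be admissible with zero mean. If* (s) *holds, or if* (r) *holds and $\int\varphi'\ne0$, then $T_\varphi$ is ergodic.*

*Proof.* Suppose not, and take a uniform set $G$. In case (r), arrange also that $S_n\varphi'/n\to\int\varphi'$ uniformly on $G$. Take $\eta$ from Lemma 2 and apply Lemma 3 with $\eta/2$. For good $j$ put
$$B_j=\{x:\delta(T^kx)<\epsilon2^{-j}\text{ for some }|k|\le2^{j+1}\},$$
which has measure $O(\epsilon)$. For other $j$ put $B_j=[0,1)$.

For small $\epsilon$, Lemma 2 gives infinitely many good $j$ and returns $(x,n)$, depending on $j$, with $N=2^j<n\le2N$ and $\delta(x_k)\ge\epsilon/N$ for $0\le k\le n$. We pass to subsequences freely, and assume that $F_x$ converges.

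For real $|u|\le\rho:=\epsilon/2$, property 2 gives $\sum_k\delta(x_k+u/N)^{-2}\le CN^2$. Since $\psi''=o(\delta^{-2})$, it follows that $N^{-2}S_n\psi''(x+u/N)\to0$ uniformly. Hence
$$S_n\varphi(x+u/N)-S_n\varphi(x)=h_j(u)+o(1)$$
uniformly, where $h_j(0)=0$, $h_j'(0)=S_n\varphi'(x)/N$, and $h_j''=\sum_\gamma N^\gamma Q_{j\gamma}$ with
$$Q_{j\gamma}(u)=\sum_{p_{ik}<0}\frac{a^+_{i\gamma}}{(u-p_{ik})^{2+\gamma}}+\sum_{p_{ik}>0}\frac{a^-_{i\gamma}}{(p_{ik}-u)^{2+\gamma}} .$$
It suffices to find $\rho_j\in(0,\rho]$ such that $h_j(\rho_ju)$ converges on $[0,1]$ to a nonconstant continuous function. This contradicts Lemma 1 with $r_j=\rho_j/N$.

In case (r), $h_j$ is linear, with slope bounded away from $0$ and $\infty$. Take $\rho_j=\rho$.

In case (s), the $Q_{j\gamma}$ are holomorphic on the connected domain $\mathbb C\setminus\{u\in\mathbb R:|u|\ge\epsilon\}$. By property 2 they are locally uniformly bounded there. Let $\gamma$ be the largest exponent with a nonzero coefficient $a$. By property 1, $a$ occurs at some $p=p_{ik}\in[-R,R]$. By properties 2 and 3,
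$$|Q_{j\gamma}(p+\mathrm it)|\ge|a|t^{-2-\gamma}-C\qquad(t>0).$$
So every limit of $Q_{j\gamma}$ is nonzero, and $N^{-\gamma}h_j''$ converges to a nonzero holomorphic function. Put $M_j=\max(N^\gamma,|h_j'(0)|)\ge1$. Then $h_j/M_j$ converges on the disc $|u|<\epsilon$ to some $h\not\equiv0$ with $h(0)=0$.

If $M_j$ is bounded, take $\rho_j=\rho$. If $M_j\to\infty$, choose $\rho_j\to0$ so that the maximum of $|h_j|$ on the disc of radius $\rho_j$ is $1$. Let $c_{jl}$ be the Taylor coefficients of $h_j$, and let $\nu$ be the order of vanishing of $h$ at $0$. Cauchy's estimates give
$$|c_{jl}|\le CM_j\rho^{-l}\le C|c_{j\nu}|\rho^{-l}\le C\rho_j^{-\nu}\rho^{-l}.$$
Thus $\sum_{l>\nu}|c_{jl}|\rho_j^l\to0$. So $h_j(\rho_ju)$ converges to a polynomial that vanishes at $0$ and has maximum modulus $1$ on the unit disc. It is nonconstant. ∎

## 5. Piecewise constant cocycles

For $v\in\mathbb R^d$ let $\varphi_v$ equal $v(\alpha)$ on $I_\alpha$. Its mean is $\langle v,\lambda\rangle$. We use the sup norm on vectors, and $\|A\|$ is the sum of the absolute values of the entries of $A$.

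### 5.1. Renormalization

Fix the permutation. We accelerate Rauzy–Veech induction by stopping each time a fixed long, positive, non-self-overlapping Rauzy loop has been completed. Facts (R1) and (R2) are standard [AGY, Y]. Fact (R3) combines theorems of Veech and Zorich (see [Y]), Forni [Fo], and Avila and Viana [AV].

**(R1)** The renormalization map $\sigma$ of the simplex of lengths has countably many full projective branches. Its iterates have uniformly bounded distortion, and cylinders of depth $k$ have diameter at most $Ce^{-ck}$. It preserves a mixing probability measure equivalent to Lebesgue measure.

**(R2)** At level $k$ we have an induced IET on an initial interval $I^k$, with length vector $\lambda^k$, and $d$ towers over it. The level $k+1$ tower of type $\alpha$ runs through a sequence of level $k$ towers, of which $A_k(\alpha,\beta)$ have type $\beta$. This sequence depends only on the branch containing $\sigma^k\lambda$. The matrices $A_k\in SL(d,\mathbb Z)$ have entries at least $2$, the function $\log\|A_0\|$ is integrable, and $\lambda^k=A_k^{\mathsf T}\lambda^{k+1}$.

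**(R3)** There is an invariant subspace $\mathcal H$ of dimension $2g$ on which the Lyapunov exponents are simple and equal to $\pm\theta_1,\dots,\pm\theta_g$, with $\theta_1>\dots>\theta_g>0$. On $\mathbb R^d/\mathcal H$ the matrices act through a finite group. The heights of the level $k$ towers, and $1/|I^k|$, are $e^{\theta_1k+o(k)}$.

The sums of $\varphi_v$ along the level $k$ towers form the vector $v_k=A_{k-1}\cdots A_0v$, and $\langle v_k,\lambda^k\rangle=\langle v,\lambda\rangle$. The *exponent* of $v$ is $\lim k^{-1}\log|v_k|$. Let $E^s$ be the space of vectors with negative exponent.

Vectors with exponent less than $\theta_1$ form a hyperplane and satisfy $\langle v_k,\lambda^k\rangle\to0$. This hyperplane is therefore $\lambda^\perp$.

**Theorem 5.** *For almost every $\lambda$ and every $v\in\lambda^\perp\setminus E^s$, the skew product $T_{\varphi_v}$ is ergodic.*

### 5.2. Reduction to independent variables

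Let $\alpha_k(x)$ be the type of the level $k$ tower containing $x$. The *digit* $D_k(x)\in\{1,\dots,A_k(\alpha_{k+1},\alpha_k)\}$ records which occurrence of that tower, inside the level $k+1$ tower, contains $x$. These data determine $x$. All floors of a tower have the same length. So, conditionally on $\boldsymbol\alpha=(\alpha_k)$, the digits are independent and uniform. **All laws below are conditional on $\boldsymbol\alpha$.**

Let $Y_k$ be the sum of $v_k(\beta)$ over the level $k$ towers preceding the occurrence $D_k$. For a finite set $J$ write $Y_J=\sum_{k\in J}Y_k$, and use the same convention for other sequences. The $Y_k$ are independent, and $|Y_k|\le\|A_k\||v_k|$.

The variable $Y_{[0,n)}(x)$ is the Birkhoff sum from the point $b_n(x)\in I^n$ below $x$ up to $x$. The point $b_n(x)$ depends only on $(\alpha_k,D_k)_{k\ge n}$.

Let $\mathcal K$ be the set of functions $K$ with $\widehat K\in C_c^\infty(\mathbb R\setminus\{0\})$. It is dense in the zero-mean subspace of $L^1(\mathbb R)$.

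**Lemma 6.** *Suppose that for almost every $\boldsymbol\alpha$, every $m$ and every $K\in\mathcal K$,*
$$\inf_{J\subset[m,\infty)}\|\operatorname{law}(Y_J)*K\|_1=0 .$$
*Then $T_{\varphi_v}$ is ergodic.*

*Proof.* Let $F$ be invariant with $|F|\le1$, and put $f(x)=\int F(x,t)K(-t)\,dt$. For $n>\max J$ we have $F(x,t)=F(b_n(x),t-Y_{[0,n)}(x))$. So the average of $f$ over the digits in $J$, with all other data fixed, has modulus at most $\|\operatorname{law}(Y_J)*K\|_1$.

Hence $\mathbb E(f\mid\boldsymbol\alpha,D_0,\dots,D_{m-1})=0$ for every $m$, and so $f=0$. Thus $F$ does not depend on $t$. It is constant because $T$ is ergodic. ∎

If $\mu$ is a positive measure of mass at most $1$ on $[-R,R]$, then Cauchy–Schwarz gives
$$\|\mu*K\|_1\le2\sqrt R\,\|\mu*K\|_2+\int_{|t|>R}|K| . \tag{6}$$

**Lemma 7.** *For each type $\beta$, two of the equally likely digit strings $(D_k,D_{k+1},D_{k+2})$ give values of $Y_{[k,k+3)}$ differing by $v_{k+2}(\beta)$. There are at most $\|A_{k+2}A_{k+1}A_k\|$ such strings.*

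*Proof.* The strings correspond to the occurrences of the level $k$ tower $\alpha_k$ in the level $k+3$ tower $\alpha_{k+3}$. This gives the count.

Every coordinate of $\lambda^{k+1}$ is at least $|I^{k+2}|$, so $I^{k+2}$ lies in the first interval of level $k+1$. Thus all level $k+2$ towers begin with the same level $k+1$ tower, and that tower contains $\alpha_k$. The level $k+2$ tower $\beta$ occurs at least twice in $\alpha_{k+3}$, so one of its occurrences is followed by another level $k+2$ tower. Take the first occurrence of $\alpha_k$ in each of these two consecutive towers. ∎

### 5.3. Exponent zero

Let $v$ have exponent $0$. Then $v\notin\mathcal H$, and by (R3) the distance from $v_k$ to $\mathcal H$ takes finitely many positive values. In the natural extension of $\sigma$, the vector $v$ is the sum of a vector in $E^s$ and a vector in the central Oseledets space, which is a complement of $\mathcal H$.

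Apply Poincaré recurrence to suitable compact sets of positive measure. For almost every $\lambda$ we obtain a sequence of $k$, independent of $v$, along which:

* $\|A_{k+2}A_{k+1}A_k\|$ is bounded;
* the angle between the central space and $\mathcal H$ is bounded below;
* $\sigma^k\lambda$ converges to a vector $\lambda'$ with rationally independent coordinates.

Along a subsequence, $v_k\to u\ne0$, and $\langle u,\lambda'\rangle=0$. So $u$ is not proportional to an integer vector, and its coordinates generate a dense subgroup of $\mathbb R$. The same holds for $Au$ whenever $A\in SL(d,\mathbb Z)$.

By Lemma 7, along a further subsequence $\operatorname{law}(Y_{[k,k+3)})$ converges to a finitely supported measure $\nu$ with $|\widehat\nu(\xi)|<1$ for all $\xi\ne0$. By (6) and Plancherel's theorem, $\|\nu^{*n}*K\|_1\to0$. Each $\nu^{*n}*K$ is an $L^1$-limit of functions $\operatorname{law}(Y_J)*K$ with $\min J\to\infty$. Lemma 6 proves Theorem 5 in this case.

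### 5.4. Positive exponent: Fourier decay

From now on $v\in\lambda^\perp$ has exponent $\theta_j$ with $2\le j\le g$. Fix an integer $q$ with
$$(q-5)\theta_1>q\theta_2, \tag{7}$$
and put $\theta=q\theta_j$. Split each group of $q$ digits into two parts:
$$Z_i=Y_{[iq,\,iq+3)},\qquad X_i=Y_{[iq+3,\,(i+1)q)} .$$

**Proposition 8.** *For almost every $\lambda$ there is $c_0>0$ such that, for all such $v$, all $\boldsymbol\alpha$ and $m$, and every compact $\Xi\subset\mathbb R\setminus\{0\}$,*
$$\sup_{\xi\in\Xi}\big|\mathbb E\,e^{2\pi\mathrm i\xi Z_{[m,n)}}\big|\le e^{-c_0n}\qquad\text{for all large }n .$$

*Proof.* Put $B_i=A_{(i+1)q-1}\cdots A_{iq}$ and $M_i=\|B_i\|$. Fix $\eta>0$ with $2d\eta<\theta_g$. Choose $M\ge1$ so that the mean of $1_{M_0>M}\log(3M_0)$ is less than $\eta$. Call a cylinder of depth $nq$ *regular* if
$$\sum_{i<n,\ M_i>M}\log(3M_i)\le\eta n .$$
Almost every $\lambda$ lies in regular cylinders for all large $n$.

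Let $\epsilon<1/(2M)$ be small. Call $\lambda$ *$n$-bad* if its cylinder is regular and some $u\in\lambda^\perp$ satisfies
$$|u|\le n,\qquad|u_{nq}|\ge e^{\theta_gn},\qquad\#\{0\le i\le n:\operatorname{dist}(u_{iq},\mathbb Z^d)\ge\epsilon\}\le\epsilon n .$$

Let $z_i\in\mathbb Z^d$ be nearest to $u_{iq}$. Then $|z_{i+1}-B_iz_i|\le M_i$. Moreover $z_{i+1}=B_iz_i$ if $M_i\le M$ and both $u_{iq}$ and $u_{(i+1)q}$ are at distance less than $\epsilon$ from $\mathbb Z^d$. So $z_n$ belongs to a set, determined by the cylinder, of cardinality at most
$$(2n+3)^d\,e^{d\eta n}\binom n{\lfloor2\epsilon n\rfloor}(3M)^{2d\epsilon n}\le e^{2d\eta n}.$$
The last inequality holds for large $n$ if $\epsilon$ is small enough.

Now we use the zero mean. Since $\langle u_{nq},\sigma^{nq}\lambda\rangle=0$, we have $|\langle z_n,\sigma^{nq}\lambda\rangle|\le\frac12$, while $|z_n|\ge\frac12e^{\theta_gn}$. For fixed $z$, the set of $\lambda'$ in the simplex with $|\langle z,\lambda'\rangle|\le\frac12$ has measure $O(1/|z|)$. By bounded distortion, the $n$-bad set has measure $O(e^{(2d\eta-\theta_g)n})$. So almost every $\lambda$ is $n$-bad for only finitely many $n$.

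Apply this to $u=\xi v$. For large $n$, uniformly in $\xi\in\Xi$, more than $\epsilon n$ indices $i\le n$ satisfy $\operatorname{dist}(\xi v_{iq},\mathbb Z^d)\ge\epsilon$. Choose $M'$ so that $M_i>M'$ has frequency less than $\epsilon/4$. Then at least $\epsilon n/2$ of these indices lie in $[m,n)$ and have $M_i\le M'$.

For such $i$, the matrix $A_{iq+1}A_{iq}$ lies in a fixed finite subset of $SL(d,\mathbb Z)$. Hence $\xi v_{iq+2}$ is also at a definite distance from $\mathbb Z^d$. Lemma 7 gives $|\mathbb E\,e^{2\pi\mathrm i\xi Z_i}|\le1-c$. Multiplying these bounds proves the proposition. ∎

### 5.5. Entropy, overlap and separation

Let $X$ be a finitely valued random variable, and let $U$ be independent and uniform on $[0,1]$. Let $p_r$ be the density of $X+rU$. With $H$ denoting Shannon entropy, define
$$H(X;r)=\int_0^1H(\lfloor X/r+t\rfloor)\,dt,\qquad \operatorname{Ov}(X;r)=\int\min\big(p_r(t),p_r(t-r)\big)\,dt .$$
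The *overlap* $\operatorname{Ov}\in[0,1]$ is concave in the law of $X$, and $\operatorname{Ov}(aX+b;|a|r)=\operatorname{Ov}(X;r)$. So it does not decrease when an independent variable is added to $X$. Also,
$$|\operatorname{Ov}(X;r)-\operatorname{Ov}(X';r)|\le4\|X-X'\|_\infty/r . \tag{8}$$

For $a<b$ we have
$$\int_a^b\operatorname{Ov}(X;e^s)\,ds-C\ \le\ H(X;e^a)-H(X;e^b)\ \le\ C\int_a^b\sqrt{\operatorname{Ov}(X;e^s)}\,ds+C. \tag{9}$$
To see this, note that $H(X;r)+\log r$ is the differential entropy of $X+rU$. If $B$ is an independent fair bit, it follows that
$$H(X;r)-H(X;2r)=H(B\mid X+rU+rB).$$
The smaller of the two conditional probabilities of $B$, say $y$, has mean $\operatorname{Ov}(X;r)/2$. Its binary entropy lies between $2y\log2$ and $2\sqrt y$. So the displayed difference lies between $\operatorname{Ov}\cdot\log2$ and $2\sqrt{\operatorname{Ov}}$. Integrate in $s=\log r$, and use that $H(X;r)$ changes by $O(1)$ when $r$ changes by a factor at most $2$. This gives (9).

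**Lemma 9.** *Let $W_1,W_2,\dots$ be independent and finitely valued, with $\operatorname{Ov}(W_i;r)\ge c>0$ for one fixed $r$. Then*
$$\lim_{R\to\infty}\lim_{n\to\infty}\operatorname{Ov}(W_1+\dots+W_n;R)=1 .$$

*Proof.* Take $r=1$ and let $\mu$ be the law of $W_i$. Its overlap is the average over $t\in[0,1]$ of $\sum_l\min(\mu(J_l),\mu(J_{l+1}))$, where $J_l=t+(l,l+1]$. Delete the final piece of length $c/4$ from every $J_l$. This lowers the average by at most $c/2$. So for some $t$, the sum over $l$ of one parity is still at least $c/4$.

Hence $\mu$ has a component of mass at least $c/2$ that is a mixture of uniform laws on pairs of points at distance between $c/4$ and $2$. Condition on the components and pairs chosen. By concavity and the law of large numbers, it suffices to treat $W=\sum\pm a_i$, with independent fair signs, $a_i\in[c/8,1]$, and variance $s^2\to\infty$.

By the Berry–Esseen theorem, the density of $W+RU$ is within $C/(sR)$ of the density of $sG+RU$, where $G$ is standard Gaussian. Integrating over $|t|\le s\sqrt R$ gives, uniformly in the $a_i$,
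$$\liminf_{s\to\infty}\operatorname{Ov}(W;R)\ge\mathbb P(|G|\le\sqrt R)-C/\sqrt R .$$
The right side tends to $1$ as $R\to\infty$. ∎

The *visit vector* of an orbit segment counts its visits to $I_1,\dots,I_d$. Let $\mathcal N(m)$ be the set of visit vectors of nonempty strings of consecutive level $mq$ towers inside one level $2mq$ tower.

**Lemma 10.** *For almost every $\lambda$ there is $C_0$ such that, for every unit vector $w$, there are infinitely many $m$ with $|\langle w,N\rangle|\ge e^{-C_0m}$ for all $N\in\mathcal N(m)$.*

*Proof.* By Borel–Cantelli, almost every $\lambda$ satisfies $|\langle z,\lambda\rangle|\ge c|z|^{-d}$ for all nonzero $z\in\mathbb Z^d$. Every $N\in\mathcal N(m)$ has $|N|\le e^{Cm}$. It is a nonnegative combination of visit vectors of level $mq$ towers. So its normalization $\bar N$ lies in the closed cylinder of depth $mq$ around $\lambda$, and $|\bar N-\lambda|\le Ce^{-cm}$.

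Let $\Lambda$ be a large integer and $m_i=\Lambda^im$, with $m$ large. We claim that any vectors $N_i\in\mathcal N(m_i)$, $1\le i\le d$, are linearly independent. Suppose that $N_1,\dots,N_i$ are independent and $i<d$. Their minors give a nonzero integer vector $z$ orthogonal to them, with $|z|\le e^{Cm_i}$ and $C$ independent of $\Lambda$. For $\Lambda$ large,
$$|\langle z,\bar N_{i+1}\rangle|\ge c|z|^{-d}-C|z|e^{-c\Lambda m_i}>0 .$$
This proves the claim.

The determinant of $N_1,\dots,N_d$ is thus a nonzero integer. Cramer's rule gives $\max_i|\langle w,N_i\rangle|\ge e^{-C_0m}$, with $C_0$ independent of $m$ and of the $N_i$. Hence at least one of $m_1,\dots,m_d$ has the required property. ∎

### 5.6. Full entropy

We first build a stationary model. In the natural extension of $\sigma$, the matrices $A_k$ and vectors $\lambda^k$ are defined for all $k\in\mathbb Z$. The top Oseledets line contains a positive vector $h$ with $\langle h,\lambda\rangle=1$. Adjoin a Markov chain $(\alpha_k)_{k\in\mathbb Z}$ with
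$$\mathbb P(\alpha_k=\beta)=h_k(\beta)\lambda^k_\beta,\qquad\mathbb P(\alpha_{k+1}=\alpha\mid\alpha_k=\beta)=A_k(\alpha,\beta)\lambda^{k+1}_\alpha/\lambda^k_\beta .$$
The resulting probability space $\Omega$ is invariant under the shift $\mathsf S$ by $q$ steps. For $k\ge0$ these are the transition probabilities of $\alpha_k(x)$. So the two laws of $(\alpha_k)_{k\ge0}$ are equivalent.

Let $w$ be a unit vector in the Oseledets line of $\theta_j$. Define independent variables $\widetilde X_i$, $i\in\mathbb Z$, in the same way as $X_i$, with $w$ in place of $v$. Put $s_i=\log|w_{iq}|$. Then $s_i$ is an integrable additive cocycle over $\mathsf S$, and $s_i/i\to\theta$ as $i\to\pm\infty$. The sequence $(\widetilde X_l)_l$ at $\mathsf S^i\omega$ has the law of $\pm e^{-s_i}(\widetilde X_{l+i})_l$ at $\omega$.

**Proposition 11.** *For almost every $(\omega,s)\in\Omega\times\mathbb R$, we have $\operatorname{Ov}(\widetilde X_{[-L,L]};e^s)\to1$ as $L\to\infty$.*

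*Proof.* Put $\Theta(\omega,s)=1-\lim_L\operatorname{Ov}(\widetilde X_{[-L,L]};e^s)$. Then $\Theta(\mathsf S^i\omega,s)=\Theta(\omega,s+s_i)$. Suppose that the invariant set $\{\omega:\int\Theta(\omega,s)\,ds>0\}$ has positive measure, and work on this set. Poincaré recurrence and $s_i\to\infty$ give $\limsup_{s\to\infty}\Theta(\omega,s)>0$ almost everywhere.

It follows that, for every $s$,
$$O_m(\omega,s):=\sup_n\operatorname{Ov}(\widetilde X_{[m,n)};e^s)\ \downarrow\ 0\qquad(m\to\infty).$$
Otherwise infinitely many disjoint blocks would have overlap bounded below at the scale $e^s$. Lemma 9 would then give $\Theta(\omega,s')\to0$ as $s'\to\infty$.

The functions $f_l(\omega)=\big|\int_0^{s_1}\sqrt{O_l(\omega,s)}\,ds\big|$ are bounded by $|s_1|$ and decrease to $0$. Take $C_0$ from Lemma 10 and $C_1>C_0/\theta$. For large $m$,
$$\int_{-C_0m}^{s_m}\sqrt{O_m(\omega,s)}\,ds\le\sum_{-C_1m\le i<m}f_{m-i}(\mathsf S^i\omega)=o(m).$$
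For the last equality, fix $l$, bound all but the last $l$ terms using $f_l$, apply Birkhoff's theorem, and let $l\to\infty$.

Now $|\widetilde X_{[m,2m)}|\le e^{2\theta m+o(m)}$ and $s_m=\theta m+o(m)$. So (9) gives
$$H(\widetilde X_{[m,2m)};e^{-C_0m})\le H(\widetilde X_{[m,2m)};e^{s_m})+o(m)\le\theta m+o(m). \tag{10}$$

On the other hand, take two different strings of the digits entering $\widetilde X_{[m,2m)}$, and complete both with the same remaining digits in $[mq,2mq)$. They specify two different level $mq$ towers inside one level $2mq$ tower. So the two values of $\widetilde X_{[m,2m)}$ differ by $\pm\langle w,N\rangle$ for some $N\in\mathcal N(m)$. By Lemma 10, for infinitely many $m$ the left side of (10) is the logarithm of the number of strings.

The number of strings for one $\widetilde X_i$ is an entry of a product of $q-3$ positive integer matrices. It is therefore at least the norm of the product of the middle $q-5$ matrices. By subadditivity, the mean logarithm of this norm is at least $(q-5)\theta_1$. By the ergodic theorem, the left side of (10) is at least $(q-5)\theta_1m-o(m)$ for infinitely many $m$. This contradicts (7). ∎

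**Corollary 12.** *For almost every $\lambda$ and $\boldsymbol\alpha$, every $v$ with exponent $\theta_j$, and every $m$,*
$$H(X_{[m,n)};1)\ge\theta n-o(n).$$

*Proof.* Fix a typical $\omega$. Rescaling $v$ changes the entropy by $O(1)$, so we may assume that $v-w$ has exponent less than $\theta_j$. For fixed $L$ and large $i$ we then have
$$\|X_{[i-L,i+L]}-\widetilde X_{[i-L,i+L]}\|_\infty\le e^{(\theta-c)i}.$$
Let $m+L\le i<n-L$, and let $s$ lie between $s_i$ and $s_{i+1}$. By (8) and monotonicity of overlap,
$$\operatorname{Ov}(X_{[m,n)};e^s)\ge\operatorname{Ov}(\widetilde X_{[i-L,i+L]};e^s)-O(e^{-ci/2}).$$
Put $f_L(\omega)=\big|\int_0^{s_1}(1-\operatorname{Ov}(\widetilde X_{[-L,L]};e^s))\,ds\big|$. Summing over $i$ gives
$$\int_0^{s_n}\big(1-\operatorname{Ov}(X_{[m,n)};e^s)\big)\,ds\le\sum_{0\le i<n}f_L(\mathsf S^i\omega)+o(n).$$
By Proposition 11, $f_L\downarrow0$. Birkhoff's theorem, followed by $L\to\infty$, shows that the left side is $o(n)$. Now apply (9). ∎

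### 5.7. End of the proof of Theorem 5

Fix $m$ and $K\in\mathcal K$. Let $\mu_n$ and $\nu_n$ be the laws of $X_{[m,n)}$ and $Z_{[m,n)}$. They and their convolution are supported in $[-R_n,R_n]$, with $R_n=e^{\theta n+o(n)}$. Take $c_0<\theta$ as in Proposition 8.

Call an interval $[l,l+1)$ *heavy* if its $\mu_n$-mass exceeds $e^{-(\theta-c_0)n}$. Let $\epsilon_n$ be the total mass of the heavy intervals. There are at most $e^{(\theta-c_0)n}$ of them, so
$$H(X_{[m,n)};1)\le\theta n-\epsilon_nc_0n+o(n).$$
Corollary 12 gives $\epsilon_n\to0$.

Let $\mu_n'$ be $\mu_n$ with the heavy intervals removed. Since $K$ is a Schwartz function,
$$\|\mu_n'*K\|_2^2\le\|\mu_n'*K\|_1\,\|\mu_n'*K\|_\infty\le Ce^{-(\theta-c_0)n}.$$
By Proposition 8 and Plancherel's theorem, convolution with $\nu_n$ multiplies the $L^2$ norm of $\mu_n'*K$ by at most $e^{-c_0n}$. So (6) gives
$$\|\operatorname{law}(Y_{[mq,nq)})*K\|_1\le\epsilon_n\|K\|_1+e^{-c_0n/2+o(n)}+o(1)\longrightarrow0 .$$
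Lemma 6 completes the proof. None of the discarded null sets depends on $v$. ∎

## 6. Proof of Theorem B

By Proposition 4 we may assume that (r) holds and $\int\varphi'=0$. We reduce to Theorem 5 by the correction method of [MMY].

Let $\varphi_k$ be the function on $I^k$ obtained by summing $\varphi$ along the level $k$ towers. Split $\varphi'$ into its parts on $\{\delta>r\}$ and $\{\delta\le r\}$. The first has variation $O(1/r)$ and mean $O(r^\varepsilon)$. The second has $L^1$ norm $O(r^\varepsilon)$.

The floors of a tower of height $h$ are disjoint. So (3) bounds the oscillation of $\varphi_k$ on its base by $C(h^{\vartheta-1}/r+r^\varepsilon)$. With $r=h^{(\vartheta-1)/2}$, this is $O(e^{-ck})$.

Let $y_k\in\mathbb R^d$ list one value of $\varphi_k$ on each base. Since $\|A_k\|=e^{o(k)}$, we have $y_{k+1}=A_ky_k+e_k$ with $|e_k|=O(e^{-ck})$, for some $c\in(0,\theta_g)$. In the natural extension, write $e_k=e_k^-+e_k^+$ along the Oseledets spaces with negative and nonnegative exponents. Put
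$$v=y_0+\sum_{k\ge0}(A_k\cdots A_0)^{-1}e_k^+ .$$
By Oseledets regularity, the norms of the projections and the deviations from exponential growth are subexponential. So the series converges, and
$$y_n-v_n=\sum_{k<n}A_{n-1}\cdots A_{k+1}e_k^--\sum_{k\ge n}(A_k\cdots A_n)^{-1}e_k^+=O(e^{-cn/2}).$$

Thus the sums of $\varphi-\varphi_v$ along level $k$ towers decay exponentially. Every orbit segment is a concatenation of full towers, at most $2\|A_k\|$ of them at each level $k$. Hence $\varphi-\varphi_v$ has uniformly bounded Birkhoff sums. It equals $u\circ T-u$ for the bounded function $u=-\limsup_nS_n(\varphi-\varphi_v)$. In particular $v\in\lambda^\perp$.

If $v\in E^s$, the same argument shows that $\varphi_v$ is the coboundary of a bounded function, and so is $\varphi$. Otherwise $T_\varphi$ is conjugate to $T_{\varphi_v}$, which is ergodic by Theorem 5. ∎

Among zero-mean functions of class (r), the coboundaries are thus defined by $\int\varphi'=0$ and $v\in E^s$. These are $d-g$ linear conditions.

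## 7. Flows

Take a transversal $I\subset M'$ that is disjoint from the saddle connections, and parametrize it by the local Hamiltonian. The return map is an IET $T$. Let $\varphi_f(x)$ be the integral of $f$ up to the first return. Then $\int_I\varphi_f=\int_{M'}f$. The flow $\Psi^f$ is ergodic if and only if $T_{\varphi_f}$ is, and it is reducible if and only if $\varphi_f$ is a coboundary.

As in [FU2, BFT], we use two properties of almost every flow. All its saddle connections are loops. And, for the standard choice of $I$, the map $T$ lies in any prescribed full-measure set of IETs.

**Passage near a saddle.** Use a chart with Hamiltonian $\operatorname{Im}z^m$ and area density $V$, and write $z^m=u+\mathrm is$. Along orbits $s$ is constant and $\dot u=m^2|z|^{2m-2}/V$. Consider the sector between the rays through $\zeta^l$ and $\zeta^{l+1}$, where $\zeta=e^{\pi\mathrm i/m}$, and suppose for notation that $s>0$ there. Its contribution to $\varphi_f$ is
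$$\int_{-u_0}^{u_0}W(z(u+\mathrm is))\,|u+\mathrm is|^{2/m-2}\,du,\qquad W=fV/m^2 .$$

Expand $W=W_0+\dots+W_{m-2}+R$, where $W_k$ is the Taylor term of degree $k$. The integrand coming from $W_k$ is homogeneous in $(u,s)$ of degree $-1-\gamma_k$, where $\gamma_k=(m-2-k)/m$. Up to functions smooth at $s=0$, its integral is therefore $c_ks^{-\gamma_k}$ for $k<m-2$, and
$$-\big(W_{m-2}(\zeta^l)+W_{m-2}(\zeta^{l+1})\big)\log s \tag{11}$$
for $k=m-2$. For $k=0$, the coefficient of $\kappa_{\gamma_0}(s)$ is a positive multiple of the value of $f$ at the saddle.

The second $s$-derivative of the integrand coming from $R$ is $O(|u+\mathrm is|^{1/m-3})$. So its integral has second derivative $O(s^{1/m-2})$.

**Proof of Theorem A.** Near an end of an interval $I_\alpha$, orbits pass either through no sector, or through a chain of sectors of one saddle joined by loops. Every chain in $M'$ occurs at some end. There $\varphi_f$ is the sum of the sector contributions and a $C^2$ function.

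Move any singular terms at the endpoints of $I$ to interior partition points by adding a coboundary. No cancellation occurs, since the orbit of an endpoint is not a saddle connection. The resulting cocycle is admissible, so Theorem B gives the dichotomy.

Only finitely many singular coefficients occur, so reducibility is given by finitely many linear conditions. If $f$ is nonzero at a saddle of $M'$, the leading coefficients along a chain at that saddle all have the same sign. Then (s) holds and $\Psi^f$ is ergodic. ∎

**The conjecture of [BFT].** Its hypotheses imply that $f$ has zero mean, and they require that an invariant distribution $\mathfrak C^{m-2}_{\sigma,\ell}(f)$ be nonzero for some saddle $\sigma$ and chain $\ell$. Apply Euler's reflection formula in the definition of that distribution. It becomes $m^2(m-2)!$ times the sum of $W_{m-2}(\zeta^l)+W_{m-2}(\zeta^{l+1})$ over the chain. By (11), case (s) holds. This proves the conjecture for almost every flow, using none of its vanishing hypotheses except zero mean.

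**Proof of Corollary D(b).** Take a transversal arc in $M'$ and an infinite outgoing separatrix in $M'$. Let $I$ be the subarc between the first two crossings of this separatrix. No interior point of $I$ hits an endpoint before returning, so every interior partition point flows into a saddle. By the computation above, both sides of each such point are singular of sign $+$, and the two endpoints of $I$ are regular. Theorem C applies. ∎

## 8. Some hypothesis is necessary

The problem in [FL] is stated for an arbitrary ergodic IET with logarithmic singularities at its discontinuities. In that generality there are counterexamples.

Let $T$ reverse the order of three intervals, with $\lambda_1=\frac12$ and $\lambda_2$ irrational. It is a tower of height two over an irrational rotation, so it is ergodic. Put $u(x)=\log x+\log|x-\beta_1|$. Direct computation gives
$$u\circ T-u=\log|x-\beta_2|-\log|x-\beta_1|+\psi(x),$$
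with $\psi$ smooth on the closure of each interval. This cocycle has zero mean and two-sided logarithmic singularities at both discontinuities, and it is a coboundary.

Keane's condition does not suffice either, if marked points are allowed. Let $T$ be the rotation by an irrational $\alpha$. Put $L(x)=\log|2\sin\pi x|$ and
$$\varphi_{a,b}(x)=L(x)-L(x-a)-L(x-b)+L(x-a-b).$$
If one of $a,b$ lies in $\mathbb Z\alpha$ modulo $1$, then $\varphi_{a,b}$ is the coboundary of a unique zero-mean function $u_{a,b}\in L^2$. This function depends continuously on the other parameter.

Move $a$ and $b$ alternately within $\mathbb Z\alpha$, by steps so small that $u_{a,b}$ converges in $L^2$. The steps can be chosen so that the limit avoids each of the countably many rational relations between $1,\alpha,a,b$. The limiting cocycle is a coboundary whose four logarithmic singularities lie on distinct orbits.
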